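\documentclass[11pt,letterpaper]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dv}{\mathrm{div}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\MA}{MA}
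\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Mob}{Mob}

\title[Entropy regularisation in arbitrary characteristic]{Special Fujita approximations and entropy regularisation in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the entropy regularisation conjecture of Boucksom--Jonsson for polarised log canonical pairs over an algebraically closed field of any characteristic, without assuming resolution of singularities. It follows that uniform K-stability is equivalent to divisorial stability in positive characteristic, and that it is an open condition on the polarisation. The main ingredient is an effective form of Li's special Fujita approximation conjecture, valid for every big Weil divisor $D$ on a normal projective variety: the mobile part of $|mD|$ computes the volume of $D$ up to $O(m^{-2})$, and the derivative of the volume in the canonical direction up to $O(m^{-1})$. We also identify the quantised entropy of Darvas--Zhang with an infimal convolution of the entropy of test configurations.
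\end{abstract}

\maketitle

\section{Introduction}

K-stability of a polarised variety $(X,L)$ was introduced in order to detect canonical K\"ahler metrics \cite{Tia97,Don02}. Its definition, and that of uniform K-stability \cite{Der16,BHJ17}, involves only intersection numbers on test configurations, and so makes sense in every characteristic. Much of its usefulness in algebraic geometry, however, comes from replacing test configurations by valuations. For complex Fano varieties this was achieved by Fujita and Li \cite{Fuj19,Li17}. For general polarisations, following work of Dervan--Legendre \cite{DL23}, Boucksom--Jonsson introduced \emph{divisorial stability}, which is tested on convex combinations of divisorial valuations. They showed that it implies uniform K-stability and is open in the ample cone \cite{BJ23}.

The converse implication is a consequence of their \emph{entropy regularisation conjecture} \cite[Conjecture 2.5]{BJ18}. This predicts that every non-Archimedean metric of finite energy is a limit of test configurations along which the entropy converges. Li related it to a conjecture on big line bundles \cite[Conjectures 4.4 and 4.7]{Li21}: there should exist \emph{special} Fujita approximations, along which the first two Riemann--Roch coefficients both converge to their expected values. Over the complex numbers these conjectures were recently proved by Trusiani \cite{Tru26}. His theorem connects uniform K-stability with the Yau--Tian--Donaldson correspondences of Boucksom--Jonsson \cite{BJ26} and Darvas--Zhang \cite{DZ26}.

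In positive characteristic, the absence of resolution of singularities and of the minimal model program is a basic obstacle to the theory; see \cite[\S2]{XZ26}. Non-Archimedean energies are available there \cite{BJ22,BJ25}, but the entropy is usually handled through simple normal crossing models and retractions onto their dual complexes. In this paper we prove both conjectures in every characteristic, and deduce the valuative description of K-stability for arbitrary polarisations.

We work over an algebraically closed field $k$ of characteristic $p\geq0$.

\begin{theorem}[See Theorem \ref{thm:thresholds} and Corollary \ref{cor:open}]\label{intro:stability}
Let $(X,B)$ be a projective log canonical pair over $k$, and let $L$ be an ample $\QQ$-line bundle. Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $(X,B;L)$ is K-semistable if and only if it is divisorially semistable;
\item $(X,B;L)$ is uniformly K-stable if and only if it is divisorially stable;
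\item uniform K-stability is an open condition on the numerical class of $L$.
\end{enumerate}
\end{theorem}

Test configurations are parametrised by the space $\cH$ of Fubini--Study metrics on the Berkovich analytification of $L$. The Monge--Amp\`ere operator maps $\cH$ onto a dense subset of the space $\cM^1$ of measures of finite energy, which also contains all divisorial measures. On $\cM^1$, the Mabuchi functional is the sum of a continuous term and the entropy $\Ent(\mu)=\int A_{X,B}\,d\mu$. Since the entropy is only lower semicontinuous, density alone does not allow one to extend an inequality from $\cH$ to $\cM^1$. What is needed is the following.

\begin{theorem}[See Theorem \ref{thm:regularisation}]\label{intro:regularisation}
In the setting of Theorem \ref{intro:stability}, for every $\mu\in\cM^1$ there are $\psi_j\in\cH$ such that $\MA(\psi_j)\to\mu$ strongly and $\Ent(\MA(\psi_j))\to\Ent(\mu)$.
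\end{theorem}

The geometric part of the proof is an estimate for complete linear systems. We write $\langle D^{N-1}\rangle\cdot W$ for $N^{-1}\frac{d}{dt}\big|_{t=0}\vol(D+tW)$.

\begin{theorem}[See Theorem \ref{thm:fujita}]\label{intro:fujita}
Let $D$ be a big Weil divisor on a normal projective variety $Y$ of dimension $N\geq2$ over $k$. Let $Y_m\to Y$ be a normal projective model resolving $|mD|$, and let $mP_m$ be the mobile part on $Y_m$. Then, as $m\to\infty$,
\[
 (P_m^N)=\vol(D)+O(m^{-2}),\qquad
 (P_m^{N-1}\cdot K_{Y_m})=\langle D^{N-1}\rangle\cdot K_Y+O(m^{-1}).
\]
\end{theorem}

Here neither $D$ nor $K_Y$ needs to be $\QQ$-Cartier. For smooth complex varieties, Theorems \ref{intro:stability} and \ref{intro:regularisation} and the existence of special Fujita approximations are due to Trusiani \cite{Tru26}, together with \cite{BJ23}. Our proofs do not use the results of \cite{Tru26}.

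The proof of Theorem \ref{intro:fujita} has two steps. First, we decompose sections of high multiples of $D$ under Frobenius, and obtain enough sections of $mD$ to show that the volume defect is $O(m^{-2})$. This step is an elementary substitute for the global generation and subadditivity of multiplier and test ideals \cite{DEL00,Tak06,Mus13}. Secondly, we show that the discrepancy of any divisor with positive degree on $P_m$ produces a gain in the mobile part of an adjoint linear system. The volume leaves so little room that the total gain must be small.

To pass to Theorem \ref{intro:regularisation} we use the quantised entropy of Darvas--Zhang \cite[\S9]{DZ26}. They compute it on a smooth model. We take instead the definition
\[
 \Ent^\beta(\varphi):=\beta\sup\bigl\{E^\NA(\psi)-E^\NA(\varphi)\ \big|\ \psi\in\cH,\ \psi\leq\varphi+\beta^{-1}A_{X,B}\text{ on }X^\dv\bigr\},
\]
which imposes a condition at every divisorial valuation. We show that finitely many of these conditions determine the supremum up to an arbitrarily small error. This replaces the use of a resolution, and leads to the following formula, in which $J_\mu(\varphi)$ is a quasi-distance between $\mu$ and $\MA(\varphi)$.

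\begin{theorem}[See Theorem \ref{thm:convolution}]\label{intro:convolution}
For every $\varphi\in\cH$ and every rational $\beta>0$,
\[
 \Ent^\beta(\varphi)=\inf_{\mu\in\cM^1}\bigl(\Ent(\mu)+\beta J_\mu(\varphi)\bigr)
 =\inf_{\mu\in\MA(\cH)}\bigl(\Ent(\mu)+\beta J_\mu(\varphi)\bigr).
\]
\end{theorem}

Theorem \ref{intro:regularisation} follows on letting $\beta\to\infty$.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} fixes our conventions on divisors, differential forms and non-Archimedean functionals. Section \ref{sec:fujita} proves Theorem \ref{intro:fujita} and involves no pluripotential theory. Section \ref{sec:entropy} proves Theorems \ref{intro:convolution} and \ref{intro:regularisation}. The applications to K-stability are in Section \ref{sec:stability}.

\section{Birational and non-Archimedean preliminaries}\label{sec:prelim}

Varieties are integral. In Sections \ref{subsec:b}--\ref{subsec:cartier}, $Y$ is a normal projective variety of dimension $N\geq2$. We work with actual divisors, and regard $H^0(Y,F)$ as a subspace of $k(Y)$.

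\subsection{Models and mobile parts}\label{subsec:b}

A \emph{model} of $Y$ is a normal projective variety with a birational morphism to $Y$. A \emph{Cartier b-divisor} is a $\QQ$-Cartier $\QQ$-divisor on some model, identified with its pullbacks. It has an order $\ord_E$ along every prime divisor $E$ over $Y$, and inequalities between b-divisors refer to these orders. Its \emph{trace} is its pushforward to $Y$, and it is \emph{exceptional} if its trace is zero. Nefness, volumes and intersection numbers are computed on any sufficiently high model.

If $P\leq Q$ are nef Cartier b-divisors, then
\begin{equation}\label{eq:ordered}
 0\leq(Q-P)\cdot P^{N-1}\leq\sum_{j=0}^{N-1}(Q-P)\cdot Q^j\cdot P^{N-1-j}=(Q^N)-(P^N),
\end{equation}
because each summand is nonnegative. For ordered non-Archimedean metrics, this estimate appears in the proof of \cite[Lemma 3.4]{Pap26}.

A nonzero finite-dimensional subspace $U\subset k(Y)$ has a \emph{mobile part} $\Mob(U)$, defined by
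\[
 \ord_E\Mob(U):=-\min_{s\in U}\ord_E(s).
\]
It is a base point free Cartier divisor on any model resolving the linear system $U$. We put $\Mob(F):=\Mob(H^0(Y,F))$. Fujita's approximation theorem states that, for a big Cartier divisor $F$, we have $l^{-N}(\Mob(lF)^N)\to\vol(F)$ as $l$ becomes large and divisible. It holds in every characteristic \cite{Tak07,LM09}.

For an integral Weil divisor $W$ on $Y$, let $W^\sharp$ be the natural pullback of \cite{dFH09}, given by $\ord_EW^\sharp:=\ord_E\cO_Y(-W)$. It is a Cartier b-divisor with trace $W$, determined on the normalised blow-up of $\cO_Y(-W)$. If $s\in H^0(Y,aW+a'W')$ with $a,a'\in\mathbb N$, then $s\,\cO_Y(-W)^a\,\cO_Y(-W')^{a'}\subset\cO_Y$, so $s$ is a section of $aW^\sharp+a'W'^\sharp$. Conversely, sections push forward. Hence
\begin{equation}\label{eq:sharp}
 \vol(W^\sharp+tW'^\sharp+Z)=\vol(W+tW')
\end{equation}
for every rational $t\geq0$ and every effective exceptional Cartier b-divisor $Z$. We call $W$ \emph{big} if $\vol(W)>0$. In that case $H^0(Y,iW)\neq0$ for all large $i$, since the same holds for the big Cartier divisor $W^\sharp$.

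\begin{lemma}\label{lem:exceptional}
If a Cartier b-divisor $\Gamma$ has trace $\leq0$, then $\Gamma\leq Z$ for some effective exceptional Cartier b-divisor $Z$.
\end{lemma}

\begin{proof}
Let $Y'$ be a model determining $\Gamma$. It is isomorphic to $Y$ outside a closed subset $S\subset Y$ of codimension at least two. After a normalised blow-up we may assume that $I_S\cO_{Y'}=\cO_{Y'}(-Z_0)$ is invertible. Then $Z_0$ is exceptional and contains every exceptional prime divisor of $Y'$. We take $Z$ to be a large multiple of $Z_0$.
\end{proof}

\subsection{Mather discrepancies}\label{subsec:mather}

Fix a nonzero rational $N$-form $\omega_0$, and put $K_{Y'}:=\operatorname{div}(\omega_0)$ on each model $Y'$. For a rational $N$-form $\theta$ we write $\ord^{\log}_E(\theta):=\ord_E(\theta)+1$. The \emph{Mather discrepancy} \cite{dFEI08} of a prime divisor $E$ over $Y$ is
\[
 \hat k_E:=\min\ord_E(dy_1\wedge\dots\wedge dy_N)\geq0,
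\]
where the $y_i$ range over functions regular at the centre of $E$ on $Y$. We set $\widehat K_{Y'/Y}:=\sum_{E\subset Y'}\hat k_EE$.

The image of $\Omega^N_Y$ in the sheaf of rational forms is $\mathfrak n\,\omega_0$ for a fractional ideal $\mathfrak n$. Thus there is a Cartier b-divisor $\mathbf K_Y$, with trace $K_Y$, such that
\begin{equation}\label{eq:nash}
 \ord_E(\omega_0)=\hat k_E+\ord_E\mathbf K_Y\qquad\text{for all }E;
\end{equation}
it is given by $\ord_E\mathbf K_Y=-\ord_E\mathfrak n$.

Fix a very ample divisor $H$, and put
\[
 T:=K_Y+(N+1)H,\qquad R:=\mathbf K_Y+(N+1)H.
\]
For $x=(x_0,\dots,x_N)\in H^0(Y,H)^{N+1}$ with $x_0\neq0$, let
\[
 \Omega_x:=x_0^{N+1}\,d(x_1/x_0)\wedge\dots\wedge d(x_N/x_0)
 =\sum_{i=0}^N(-1)^ix_i\,dx_0\wedge\dots\wedge\widehat{dx_i}\wedge\dots\wedge dx_N.
\]
Multiplying every $x_i$ by a local equation $f$ of $H$ multiplies $\Omega_x$ by $f^{N+1}$. Therefore
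\begin{equation}\label{eq:jacobian}
 \ord_E(\Omega_x)+(N+1)\ord_EH\geq\hat k_E\geq0.
\end{equation}
The differentials of affine coordinates generate $\Omega^1_Y$. So, for each $E$, the first inequality is an equality for some $x$ such that $x_0$ generates $\cO_Y(H)$ at the centre of $E$. By \eqref{eq:nash}, this says that $R$ is the mobile part of the subspace of $H^0(Y,T)$ spanned by the functions $\Omega_x/\omega_0$. In particular, $R$ is nef.

\subsection{The Cartier operator}\label{subsec:cartier}

Suppose that $p>0$, and let $q=p^e$. We recall the properties of the iterated Cartier operator $\cC^e$ on rational $N$-forms; see \cite[\S1.3]{BK05}. It is additive and satisfies $\cC^e(g^q\theta)=g\,\cC^e(\theta)$. On the smooth locus of any model it induces a surjection $\mathrm{Fr}^e_*\omega\to\omega$.

If $dy_1\wedge\dots\wedge dy_N\neq0$, the monomials $y^a$ with $0\leq a_i<q$ form a basis of $k(Y)$ over $k(Y)^q$. Put $\eta:=\bigwedge_i dy_i/y_i$. For $b\in\mathbb Z^N$, the form $\cC^e(y^b\eta)$ equals $y^{b/q}\eta$ if $q$ divides $b$, and is zero otherwise.

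Finally, for every prime divisor $E$ over $Y$,
\begin{equation}\label{eq:cartier}
 \ord_E^{\log}\cC^e(\theta)\geq q^{-1}\ord^{\log}_E(\theta).
\end{equation}
Indeed, let $\pi$ be a uniformiser and $j:=\lceil q^{-1}\ord^{\log}_E(\theta)\rceil$. Then $\pi^{-q(j-1)}\theta$ is regular along $E$, and hence so is $\pi^{-(j-1)}\cC^e(\theta)$.

\subsection{Test configurations and Fubini--Study metrics}\label{subsec:FS}

Let $X$ be a normal projective variety of dimension $n\geq1$, let $L$ be an ample $\QQ$-Cartier $\QQ$-divisor, and put $V:=(L^n)$. We follow \cite{BJ22}, where the characteristic is arbitrary. We write $X^\an$ for the Berkovich analytification with respect to the trivial absolute value. Its subset $X^\dv$ consists of the valuations $c\ord_F$, with $c\in\QQ_{\geq0}$ and $F$ a prime divisor over $X$. The case $c=0$ is the trivial valuation $v_{\mathrm{triv}}$.

Let $t$ be the coordinate on $\PP^1$, and put $X_0:=X\times\{0\}$. We also write $L$ for its pullback to $X\times\PP^1$. By a \emph{test configuration} we mean a $\mathbb G_m$-equivariant model $\cX$ of $X\times\PP^1$ which is an isomorphism away from $X_0$. Write $\cX_0=\sum b_EE$. Each component $E$ defines a valuation $v_E\in X^\dv$, with
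\begin{equation}\label{eq:gauss}
 \ord_E\Bigl(\sum_\lambda s_\lambda t^{-\lambda}\Bigr)=b_E\min_\lambda\bigl(v_E(s_\lambda)-\lambda\bigr),\qquad s_\lambda\in k(X).
\end{equation}
We call these divisors \emph{central}. The map $E\mapsto v_E$ is a bijection from central divisors over $X\times\PP^1$ onto $X^\dv$; see \cite[\S4]{BHJ17}.

The space $\cH$ consists of the functions $\psi=m^{-1}\max_i(\log|s_i|+\lambda_i)$ on $X^\an$, where the sections $s_i\in H^0(X,mL)$ have no common zero and $\lambda_i\in\mathbb Z$. They are continuous and attain their maximum at $v_{\mathrm{triv}}$. Each $\psi\in\cH$ corresponds to a relatively semiample $\QQ$-divisor $\cL_\psi$ on a test configuration. It agrees with $L$ away from the central fibre, and
\[
 \ord_E\cL_\psi=\ord_EL+b_E\psi(v_E)
\]
for central $E$. The energy and the Monge--Amp\`ere measure are
\[
 E^\NA(\psi):=\frac{(\cL_\psi^{n+1})}{(n+1)V},\qquad
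 \MA(\psi):=\frac1V\sum_Eb_E(\cL_\psi^n\cdot E)\,\delta_{v_E},
\]
and we put $J^\NA(\psi):=\sup\psi-E^\NA(\psi)$.

We will use the following description of the nonnegative elements of $\cH$. Let
\begin{equation}\label{eq:graded}
 U=\bigoplus_{\lambda\geq0}U_\lambda t^{-\lambda},\qquad U_\lambda\subset H^0(X,mL),
\end{equation}
be finite-dimensional, with $U_0$ base point free. Then $\Mob(U)=m\cL_\psi$, where $\psi\geq0$ is the metric defined by the pairs $(s,\lambda)$ with $s$ in a basis of $U_\lambda$. Every $\psi\geq0$ in $\cH$ arises in this way. To see this, discard the terms with $\lambda_i<0$, and add a basis of $H^0(X,mL)$ with weight zero. In particular, $\cL_\psi$ is semiample when $\psi\geq0$.

\subsection{Measures of finite energy}

The energy of a Radon probability measure $\mu$ on $X^\an$ is
\[
 \|\mu\|:=\sup_{\psi\in\cH}\Bigl(E^\NA(\psi)-\int\psi\,d\mu\Bigr).
\]
The measures of finite energy form the space $\cM^1$. Its \emph{strong topology} is the coarsest refinement of the weak topology for which $\|\cdot\|$ is continuous. It contains the set $\cM^\dv$ of probability measures with finite support in $X^\dv$, and $\MA(\cH)\subset\cM^\dv$. For $\mu\in\cM^1$ and $\varphi\in\cH$ we set
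\[
 J_\mu(\varphi):=\|\mu\|-E^\NA(\varphi)+\int\varphi\,d\mu.
\]
By definition, $\inf_\varphi J_\mu(\varphi)=0$.

The following facts do not involve log discrepancies, and hold in every characteristic. See \cite[\S\S7, 9, 10, 12]{BJ22}, \cite[\S2]{BJ23} and \cite{BJ25}.

\begin{theorem}[Boucksom--Jonsson]\label{thm:BJ}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $\psi\in\cH$ we have $\|\MA(\psi)\|=E^\NA(\psi)-\int\psi\MA(\psi)$. This number lies between $n^{-1}J^\NA(\psi)$ and $nJ^\NA(\psi)$.
\item The strong topology is defined by a quasi-metric $d$ satisfying $d(\mu,\MA(\varphi))=J_\mu(\varphi)$. Here symmetry and the triangle inequality hold up to multiplicative constants.
\item The operator $\MA$ extends to the space $\mathcal E^1$ of finite-energy metrics, and induces a topological embedding $\mathcal E^1/\mathbb R\to\cM^1$ for the strong topologies.
\item For $\theta\in N^1(X)_{\mathbb R}$ there is a strongly continuous function $\nabla_\theta\|\cdot\|$ on $\cM^1$, bounded in absolute value by a multiple of $\|\cdot\|$, such that
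\[
 \nabla_\theta\|\MA(\psi)\|=V^{-1}(\theta\cdot\cL_\psi^n)-nV^{-1}(\theta\cdot L^{n-1})E^\NA(\psi).
\]
\item Both functionals are defined for every ample class $\omega\in N^1(X)_{\mathbb R}$, on the same space $\cM^1$. As $\omega'\to\omega$, the differences $\|\mu\|_{\omega'}-\|\mu\|_\omega$ and $\nabla_\theta\|\mu\|_{\omega'}-\nabla_\theta\|\mu\|_\omega$ are $o(1)\|\mu\|_\omega$, uniformly in $\mu$.
\end{enumerate}
\end{theorem}

\subsection{Entropy and stability}\label{subsec:entropy}

Let $B$ be an effective $\QQ$-divisor such that $K_X+B$ is $\QQ$-Cartier. The log discrepancy $A_{X,B}$ is defined on $X^\dv$ using normal models. We assume throughout that $(X,B)$ is \emph{log canonical}, meaning that $A_{X,B}\geq0$ on $X^\dv$.

Let $E$ be central, with $v_E=c\ord_F$. By \eqref{eq:gauss}, $b_E^{-1}\ord_E$ is the monomial valuation with weights $(c,1)$ along $F\times\PP^1$ and $X_0$. The formula for the log discrepancy of a monomial valuation gives
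\begin{equation}\label{eq:aE}
 a_E:=b_EA_{X,B}(v_E)=\ord_E^{\log}(\omega_0)-\ord_E\bigl(K_{X\times\PP^1}+B\times\PP^1+X_0\bigr),
\end{equation}
where $K_{X\times\PP^1}=\operatorname{div}(\omega_0)$.

The next lemma shows that $A_{X,B}$ has a lower semicontinuous extension to $X^\an$. For related results in positive characteristic, see \cite{Can20}.

\begin{lemma}\label{lem:lsc}
For each $v\in X^\dv$ there is $f\in C^0(X^\an)$ with $f\leq A_{X,B}$ on $X^\dv$ and $f(v)=A_{X,B}(v)$.
\end{lemma}

\begin{proof}
Write $v=c\ord_F$. A form $\eta=\bigwedge_{i=1}^ndy_i/y_i$ has at most a simple pole along each prime divisor over $X$. Choose $y_1$ to be a uniformiser along $F$, and $y_2,\dots,y_n$ to lift a separating transcendence basis of $k(F)$. Then $\eta$ has a simple pole along $F$. The $\QQ$-divisor $\Delta:=-\operatorname{div}(\eta)-B$ on $X$ is $\QQ$-Cartier, and for every prime divisor $F'$ over $X$,
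\[
 A_{X,B}(\ord_{F'})=\ord_{F'}(\eta)+1+\ord_{F'}\Delta\geq\ord_{F'}\Delta,
\]
with equality for $F'=F$. Write $\Delta=\Delta_1-\Delta_2$ with $\Delta_i$ effective and $\QQ$-Cartier. The functions $w\mapsto w(\Delta_i)\in[0,+\infty]$ are continuous on $X^\an$, and we take
\[
 f(w):=\max\bigl\{0,\ \min\{w(\Delta_1),v(\Delta_1)\}-w(\Delta_2)\bigr\}.\qedhere
\]
\end{proof}

We extend $A_{X,B}$ to $X^\an$ as the supremum of all continuous functions that are at most $A_{X,B}$ on $X^\dv$. By Lemma \ref{lem:lsc}, this is the greatest lower semicontinuous extension, as in \cite{BJ23}. The \emph{entropy} and the \emph{Mabuchi functional} on $\cM^1$ are
\[
 \Ent(\mu):=\int A_{X,B}\,d\mu\in[0,+\infty],\qquad
 \mathrm M(\mu):=\Ent(\mu)+\nabla_{K_X+B}\|\mu\|.
\]
The entropy is weakly lower semicontinuous. For $\psi\in\cH$, the number $\mathrm M(\MA(\psi))$ is the usual non-Archimedean Mabuchi functional of the test configuration \cite[\S7]{BHJ17}.

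\begin{definition}\label{def:stability}
For $\mathcal S\subset\cM^1$, let
\[
 \sigma(\mathcal S):=\sup\{\sigma\in\mathbb R\mid\mathrm M\geq\sigma\|\cdot\|\text{ on }\mathcal S\}.
\]
The polarised pair $(X,B;L)$ is \emph{K-semistable} if $\sigma(\MA(\cH))\geq0$, and \emph{uniformly K-stable} if $\sigma(\MA(\cH))>0$. It is \emph{divisorially semistable} if $\sigma(\cM^\dv)\geq0$, and \emph{divisorially stable} if $\sigma(\cM^\dv)>0$.
\end{definition}

By Theorem \ref{thm:BJ}(i), the first two notions are those of \cite[\S8]{BHJ17}. The last two are those of \cite{BJ23}.

\section{Effective special Fujita approximations}\label{sec:fujita}

In this section $Y$ is a normal projective variety of dimension $N\geq2$, and $\omega_0$, $H$, $T$ and $R$ are as in Section \ref{subsec:mather}. The letter $C$ denotes constants which may change from line to line.

\subsection{Extracting roots of sections}

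\begin{lemma}\label{lem:root}
Let $F$ be a big integral Weil divisor on $Y$, and let $0\neq s\in H^0(Y,lF)$ with $l\geq1$. Let $E_0$ be a prime divisor over $Y$, and let $\Sigma$ be a finite set of prime divisors over $Y$. There is $0\neq u\in H^0(Y,F+T)$ such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\ord_{E_0}(u)\leq l^{-1}\ord_{E_0}(s)-\ord_{E_0}R$;
\item $\ord_E^{\log}(u\omega_0)+(N+1)\ord_EH\geq l^{-1}\ord_E(s)$ for every $E\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Section \ref{subsec:mather}, we can choose $x$ such that the functions $y_i:=x_i/x_0$ are regular at the centre of $E_0$, and $\Omega:=\Omega_x$ satisfies
\[
 \ord_{E_0}(\Omega/\omega_0)=-\ord_{E_0}R.
\]
Note that $\Omega=x_0\cdots x_N\,\eta$, where $\eta=\bigwedge_idy_i/y_i$.

Since $F$ is big, each residue class modulo $l$ contains an integer $i>0$ for which there is a nonzero $s'_i\in H^0(Y,iF)$. Fix one such pair in each class. For large $q\equiv i\pmod l$, put $s_q:=s^{(q-i)/l}s'_i\in H^0(Y,qF)$. If $q$ is large enough, then
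\begin{equation}\label{eq:close}
 \bigl|q^{-1}\ord_E(s_q)-l^{-1}\ord_E(s)\bigr|<l^{-1}\qquad\text{for all }E\in\Sigma\cup\{E_0\}.
\end{equation}

Suppose first that $p>0$. Take $q=p^e$ satisfying \eqref{eq:close}, and write
\[
 s_q=\sum_{0\leq a_i<q}g_a^q\,y^a,\qquad g_a\in k(Y).
\]
Then $g_a\eta=\cC^e(s_qy^{-a}\eta)$, and hence
\[
 g_a\Omega=\cC^e\bigl(s_q\cdot y^{-a}(x_0\cdots x_N)^{q-1}\cdot\Omega\bigr).
\]
The middle factor is a monomial of degree $(N+1)(q-1)$ in the $x_i$, with nonnegative exponents. Its order along any $E$ is therefore at least $-(N+1)(q-1)\ord_EH$. By \eqref{eq:jacobian} and \eqref{eq:cartier},
\begin{equation}\label{eq:strict}
 \ord_E^{\log}(g_a\Omega)+(N+1)\ord_EH\geq q^{-1}\bigl(\ord_E(s_q)+1\bigr)>q^{-1}\ord_E(s_q)
\end{equation}
for every prime divisor $E$ over $Y$.

Since $\ord_{E_0}(y_i)\geq0$, there is an index $a$ with $q\ord_{E_0}(g_a)\leq\ord_{E_0}(s_q)$. Set $u:=g_a\Omega/\omega_0$. For a prime divisor $E\subset Y$, inequality \eqref{eq:strict} gives $\ord_E(u)+\ord_ET+1>-\ord_EF$. Thus $u\in H^0(Y,F+T)$. Moreover, (a) and (b) hold with $q^{-1}\ord(s_q)$ in place of $l^{-1}\ord(s)$. All the other terms in (a) and (b) are integers, so \eqref{eq:close} gives (a) and (b) as stated.

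Now suppose that $p=0$. Let $U_1\subset H^0(Y,F+T)$ be the subspace defined by (b). Let $U_2\subset U_1$ be the subspace on which
\[
 \ord_{E_0}(u)>l^{-1}\ord_{E_0}(s)+\ord_{E_0}(\Omega/\omega_0).
\]
We must show that $\dim U_1>\dim U_2$. Both are spaces of sections of Weil divisors on a model $Y'$ which determines $(F+T)^\sharp$ and contains $\Sigma\cup\{E_0\}$.

Spread out $Y'\to Y$, these divisors, $\omega_0$, $x$, $s$ and the $s'_i$ over a finitely generated subring of $k$. On the geometric fibre over a general closed point, the varieties remain normal, the finitely many prime divisors involved remain prime, and the orders of the chosen functions and forms are unchanged. By generic flatness and base change, $\dim U_1$ and $\dim U_2$ are unchanged as well. The argument above applies to this fibre and gives the required inequality.
\end{proof}

\subsection{Generation of adjoint systems}

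The following is a standard application of Castelnuovo--Mumford regularity. In positive characteristic the argument is that of \cite{Kee08}.

\begin{lemma}\label{lem:adjoint}
Let $M$ be a big and base point free Cartier divisor on a model $Y'$. Let $E\subset Y'$ be a prime divisor with $(M^{N-1}\cdot E)>0$. Then $E$ is not a fixed component of $|K_{Y'}+(N+1)M|$, and in particular this linear system is nonempty.
\end{lemma}

\begin{proof}
A general choice of $N+1$ sections defines a morphism $f:Y'\to\PP^N$ with $f^*\cO(1)=\cO(M)$. It is surjective and generically finite, and $f(E)$ is a divisor. Let $\xi$ be the generic point of $f(E)$. Then $f$ is finite over a neighbourhood of $\xi$. The points of $f^{-1}(\xi)$ have codimension one, so they lie in the smooth locus of $Y'$.

It suffices to show that $f_*\omega_{Y'}\otimes\cO(N+1)$ is generated at $\xi$ by global sections. For this we construct a coherent sheaf $\mathcal G$, with a map $\mathcal G\to f_*\omega_{Y'}$ surjective at $\xi$, such that $H^i(\PP^N,\mathcal G(j))=0$ for all $i,j>0$. Then $\mathcal G(N+1)$ is $0$-regular, and hence globally generated.

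If $p>0$, take $\mathcal G:=\mathrm{Fr}^e_*f_*\omega_{Y'}$, with the map induced by $\cC^e$. We have $H^i(\mathcal G(j))=H^i(f_*\omega_{Y'}\otimes\cO(p^ej))$, which vanishes for large $e$ by Serre's theorem. If $p=0$, let $\mathcal G$ be the direct image of the canonical sheaf of a resolution of $Y'$. The vanishing then follows from the theorems of Grauert--Riemenschneider and Kawamata--Viehweg.
\end{proof}

\subsection{A second-order estimate for the volume}

The lower bound below is the estimate used by Boucksom--Favre--Jonsson \cite{BFJ09} to differentiate the volume; see \cite{Cut15} for arbitrary fields. The upper bound comes from concavity. Compare the $C^{1,1}$ regularity theorem of Cao--Tosatti \cite{CT25}.

\begin{lemma}\label{lem:volume}
Let $Y'$ be a model, fix a norm on $N^1(Y')_{\mathbb R}$, and let $\mathcal K$ be a compact subset of the big cone. There are $C,\tau>0$ with the following property. Let $F$ and $\Gamma$ be $\QQ$-Cartier $\QQ$-divisors on $Y'$ with $[F]\in\mathcal K$ and $\|\Gamma\|\leq\tau$. Then every nef Cartier b-divisor $P\leq F$ satisfies
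\[
 \bigl|\vol(F+\Gamma)-(P^N)-N(P^{N-1}\cdot\Gamma)\bigr|\leq2\bigl(\vol(F)-(P^N)\bigr)+C\|\Gamma\|^2.
\]
\end{lemma}

\begin{proof}
Fix an ample class $h$ such that $h-\alpha$ is ample for all $\alpha\in\mathcal K$ and all $\alpha$ of norm at most one. Put $\epsilon:=\|\Gamma\|$, so that $\epsilon h\pm\Gamma$ are nef. Since $h-P$ is pseudoeffective, $(P^j\cdot h^{N-j})\leq(h^N)$ for all $j$.

Siu's inequality \cite[Theorem 2.2.15]{Laz04}, whose proof is independent of the characteristic, states that $\vol(\alpha-\alpha')\geq(\alpha^N)-N(\alpha^{N-1}\cdot\alpha')$ for nef classes $\alpha$ and $\alpha'$. Taking $\alpha=P+\epsilon h+\Gamma$ and $\alpha'=\epsilon h$, we obtain
\begin{equation}\label{eq:siu}
\begin{aligned}
 \vol(F+\Gamma)&\geq(P^N)+N\bigl(P^{N-1}\cdot(\epsilon h+\Gamma)\bigr)-N\bigl((P+2\epsilon h)^{N-1}\cdot\epsilon h\bigr)\\
 &\geq(P^N)+N(P^{N-1}\cdot\Gamma)-C\epsilon^2.
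\end{aligned}
\end{equation}

The function $\vol^{1/N}$ is concave on the big cone \cite[Corollary 4.12]{LM09}, and hence Lipschitz near $\mathcal K$. Let $z_0$ and $z_\pm$ be its values at $F$ and $F\pm\Gamma$. Then $z_++z_-\leq2z_0$, and $z_\pm^N\leq z_0^N+Nz_0^{N-1}(z_\pm-z_0)+C\epsilon^2$. Therefore
\[
 \vol(F+\Gamma)+\vol(F-\Gamma)\leq2\vol(F)+C\epsilon^2.
\]
Applying \eqref{eq:siu} to $-\Gamma$ now gives the upper bound.
\end{proof}

\subsection{The approximation theorem}

\begin{theorem}\label{thm:fujita}
Let $D$ be a big integral Weil divisor on $Y$. For large $m$, put $P_m:=m^{-1}\Mob(mD)$, and let $Y_m$ be any model resolving $|mD|$. Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $0\leq\vol(D)-(P_m^N)\leq Cm^{-2}$;
\item for every Cartier b-divisor $\Gamma$ with trace $W$, the derivative defining $\langle D^{N-1}\rangle\cdot W$ exists, and
\[
 (P_m^{N-1}\cdot\Gamma)=\langle D^{N-1}\rangle\cdot W+O(m^{-1});
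\]
\item $0\leq(P_m^{N-1}\cdot\widehat K_{Y_m/Y})\leq Cm^{-1}$.
\end{enumerate}
In particular, $(P_m^{N-1}\cdot K_{Y_m})=\langle D^{N-1}\rangle\cdot K_Y+O(m^{-1})$.
\end{theorem}

\begin{proof}
We first prove (i). The lower bound holds because $P_m\leq D^\sharp$. For large $m$, the classes of $F_m:=D^\sharp-m^{-1}R$ lie in a compact subset of the big cone of a fixed model $Y'$. For large and divisible $l$, put
\[
 P:=(lm)^{-1}\Mob\bigl(H^0(Y',lmF_m)\bigr)\leq F_m.
\]
We have $H^0(Y',lmF_m)\subset H^0(Y,l(mD-T))$. Given $E_0$, apply Lemma \ref{lem:root}(a), with $F=mD-T$, to a section of $lmF_m$ of minimal order along $E_0$. As $E_0$ is arbitrary, we obtain
\[
 P_m\geq P+m^{-1}R.
\]
All three b-divisors are nef. By \eqref{eq:ordered}, and Lemma \ref{lem:volume} applied to $F_m$ and $m^{-1}R$,
\[
 (P_m^N)\geq(P^N)+Nm^{-1}(P^{N-1}\cdot R)\geq\vol(D)-2\bigl(\vol(F_m)-(P^N)\bigr)-Cm^{-2}.
\]
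Here $C$ is independent of $l$ and $m$. Letting $l\to\infty$ and using Fujita's theorem proves (i).

For (ii), put $\gamma_m:=(P_m^{N-1}\cdot\Gamma)$. By (i) and Lemma \ref{lem:volume},
\begin{equation}\label{eq:expansion}
 \bigl|\vol(D^\sharp+\epsilon\Gamma)-\vol(D)-N\epsilon\gamma_m\bigr|\leq C(m^{-2}+\epsilon^2)
\end{equation}
for all small rational $\epsilon$. Comparing this for $m$ and $m'\geq m$, with $\epsilon=1/m$, gives $|\gamma_m-\gamma_{m'}|\leq C/m$. Thus $\gamma_m=\gamma(\Gamma)+O(m^{-1})$ for some number $\gamma(\Gamma)$. Letting $m\to\infty$ in \eqref{eq:expansion} shows that $N\gamma(\Gamma)$ is the derivative of $\vol(D^\sharp+\epsilon\Gamma)$ at $\epsilon=0$.

The function $\gamma$ is linear, and it is nonnegative on effective b-divisors. By \eqref{eq:sharp}, it vanishes on effective exceptional b-divisors. By Lemma \ref{lem:exceptional}, it then vanishes on all exceptional ones. Hence $\gamma(\Gamma)$ depends only on $W$, which we may assume to be integral. Applying \eqref{eq:sharp} to $W^\sharp$ and $(-W)^\sharp$ shows that both one-sided derivatives of $\vol(D+\epsilon W)$ equal $N\gamma(\Gamma)$. This proves (ii).

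For (iii), set
\[
 \epsilon:=\frac1{(N+1)m},\qquad P':=P_m+\epsilon R,\qquad Q:=\epsilon\Mob\bigl((N+1)mD+T\bigr).
\]
Since $R$ is the mobile part of a subspace of $H^0(Y,T)$, multiplication of sections gives $P'\leq Q$. We claim that
\begin{equation}\label{eq:gain}
 \ord_E(Q-P')\geq\epsilon\hat k_E
\end{equation}
for every prime divisor $E\subset Y_m$ with $(P_m^{N-1}\cdot E)>0$.

By (i), $P_m$ is big for large $m$. Lemma \ref{lem:adjoint} therefore gives a section $g$ of $K_{Y_m}+(N+1)mP_m$ with
\[
 -\ord_E(g)=\ord_E(\omega_0)+(N+1)m\ord_EP_m.
\]
Choose $x_0\in H^0(Y,H)$ generating $\cO_Y(H)$ at the centre of $E$. Then $gx_0^{N+1}$ belongs to $H^0(Y,(N+1)mD+T)$, and \eqref{eq:nash} gives
\[
 -\ord_E(gx_0^{N+1})=\hat k_E+\ord_E\bigl(R+(N+1)mP_m\bigr).
\]
This proves \eqref{eq:gain}.

Using \eqref{eq:gain}, the nefness of $R$, and \eqref{eq:ordered}, we find
\[
 \epsilon\,(P_m^{N-1}\cdot\widehat K_{Y_m/Y})\leq(Q-P')\cdot P_m^{N-1}\leq(Q-P')\cdot P'^{N-1}\leq(Q^N)-(P'^N).
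\]
We have $(P'^N)\geq(P_m^N)+N\epsilon(P_m^{N-1}\cdot R)$. On the other hand, $Q\leq D^\sharp+\epsilon T^\sharp$, so (i) and Lemma \ref{lem:volume} give
\[
 (Q^N)\leq\vol(D^\sharp+\epsilon T^\sharp)\leq(P_m^N)+N\epsilon(P_m^{N-1}\cdot T^\sharp)+Cm^{-2}.
\]
Consequently,
\[
 (P_m^{N-1}\cdot\widehat K_{Y_m/Y})\leq N\bigl(P_m^{N-1}\cdot(T^\sharp-R)\bigr)+Cm^{-1}.
\]
The b-divisor $T^\sharp-R$ is exceptional, so the right-hand side is $O(m^{-1})$ by (ii). This proves (iii). The last assertion follows from \eqref{eq:nash}, (iii), and (ii) applied to $\mathbf K_Y$.
\end{proof}

\begin{remark}
Li's conjecture asks for ample approximants. Since $P_m$ is nef and big, we can write $P_m=H_m+Z_m$ on $Y_m$, with $H_m$ ample and $Z_m$ effective. For small rational $\epsilon_m>0$, the divisor $P_m-\epsilon_mZ_m$ is ample and satisfies the estimates of Theorem \ref{intro:fujita}. The model $Y_m$ is normal in general. It can be chosen smooth whenever resolutions exist.
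\end{remark}

\section{Comparison of the entropy functionals}\label{sec:entropy}

We return to a polarised log canonical pair $(X,B;L)$. For $\varphi\in\cH$ and $\beta\in\QQ_{>0}$, put
\[
 E^\beta(\varphi):=\sup\bigl\{E^\NA(\psi)\ \big|\ \psi\in\cH,\ \psi\leq\varphi+\beta^{-1}A_{X,B}\text{ on }X^\dv\bigr\},
\]
so that $\Ent^\beta(\varphi)=\beta\bigl(E^\beta(\varphi)-E^\NA(\varphi)\bigr)$. Since $A_{X,B}\geq0$ and $A_{X,B}(v_{\mathrm{triv}})=0$, we have
\[
 E^\NA(\varphi)\leq E^\beta(\varphi)\leq\sup\varphi.
\]

\subsection{Reduction to finitely many valuations}

\begin{proposition}\label{prop:finite}
Let $\varphi\in\cH$ satisfy $\varphi\geq1$, and let $\beta\in\QQ_{>0}$ and $\varepsilon>0$. There is a finite set $\Sigma\subset X^\dv$ such that
\[
 E^\NA(\psi)\leq E^\beta(\varphi)+\varepsilon
\]
for every $\psi\in\cH$ with $\psi\geq0$ and $\psi\leq\varphi+\beta^{-1}A_{X,B}$ on $\Sigma$.
\end{proposition}

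\begin{proof}
We work on $Y:=X\times\PP^1$, with $N=n+1$, and identify $X^\dv$ with the set of central divisors. Put $c:=\sup\varphi\in\QQ$ and
\[
 T':=T+B\times\PP^1+X_0.
\]
This divisor is $\QQ$-Cartier, and $T'\geq T$. Fix an integer $r\geq\beta$ such that $r(L+X_0)-T'$ is ample. Then fix $m$ such that $F:=m(L+cX_0)$ is Cartier and
\begin{equation}\label{eq:choice}
 (1+r/m)^{n+1}E^\beta(\varphi)\leq E^\beta(\varphi)+\varepsilon.
\end{equation}

Let $U\subset H^0(Y,F+T)$ be the subspace of sections $u$ such that
\begin{equation}\label{eq:condition}
 -\ord_E(u)\leq\ord_E(m\cL_\varphi+T')+(m\beta^{-1}+1)a_E
\end{equation}
for every central $E$. Since $H^0(Y,F+T)$ is finite-dimensional, $U$ is already cut out by the conditions \eqref{eq:condition} for $E$ in some finite set $\Sigma$. We add $v_{\mathrm{triv}}$ to $\Sigma$.

Let $\psi$ be as in the statement. We claim that $U\neq0$ and
\begin{equation}\label{eq:domination}
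 \Mob(U)\geq m\cL_\psi+R.
\end{equation}
The condition at $v_{\mathrm{triv}}$ gives $0\leq\psi\leq c$. Hence, for divisible $l$, we have $lm\cL_\psi=\Mob(U_\psi)$ for a subspace $U_\psi\subset H^0(Y,lF)$. Given a prime divisor $E_0$ over $Y$, choose $s\in U_\psi$ of minimal order along $E_0$, and let $u$ be the section given by Lemma \ref{lem:root}. For $E\in\Sigma$,
\[
 l^{-1}\ord_E(s)\geq-m\ord_E\cL_\psi\geq-m\ord_E\cL_\varphi-m\beta^{-1}a_E.
\]
By \eqref{eq:aE}, the left-hand side of Lemma \ref{lem:root}(b) equals $\ord_E(u)+a_E+\ord_ET'$. Thus $u$ satisfies \eqref{eq:condition} for $E\in\Sigma$, and so $u\in U$. Lemma \ref{lem:root}(a) now gives \eqref{eq:domination} along $E_0$, which proves the claim.

It remains to construct an element of $\cH$ from $U$. Consider the semiample Cartier b-divisor
\[
 Q:=\Mob(U)+r(L+X_0)-T'.
\]
Since $\Mob(U)\leq F+T'$, we have $Q\leq(m+r)L+(mc+r)X_0$. Moreover, $L+X_0\leq\cL_\varphi$, $r\geq\beta$ and $a_E\geq0$. Hence \eqref{eq:condition} gives
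\begin{equation}\label{eq:Qbound}
 \ord_EQ\leq(m+r)\bigl(\ord_E\cL_\varphi+\beta^{-1}a_E\bigr)
\end{equation}
for every central $E$.

For divisible $j$, we can write $jQ=\Mob(U')$ with
\[
 U'\subset\bigoplus_{\lambda=0}^{j(mc+r)}H^0\bigl(X,j(m+r)L\bigr)\,t^{-\lambda}.
\]
Let $U''$ be spanned by $H^0(X,j(m+r)L)$ and by the homogeneous components of the elements of $U'$. It has the form \eqref{eq:graded}, so $\Mob(U'')=j(m+r)\cL_{\psi'}$ for some $\psi'\in\cH$. Since $U'\subset U''$, we have $(m+r)\cL_{\psi'}\geq Q$.

By \eqref{eq:gauss}, passing to homogeneous components does not decrease the order along a central divisor. As $L\leq\cL_\varphi$, the bound \eqref{eq:Qbound} therefore also holds for $(m+r)\cL_{\psi'}$. In other words,
\[
 \psi'\leq\varphi+\beta^{-1}A_{X,B}\quad\text{on all of }X^\dv,
\]
and so $E^\NA(\psi')\leq E^\beta(\varphi)$.

Finally, \eqref{eq:domination} shows that $(m+r)\cL_{\psi'}$ dominates the sum of $m\cL_\psi$ and a nef b-divisor. By \eqref{eq:ordered},
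\[
 m^{n+1}E^\NA(\psi)\leq(m+r)^{n+1}E^\NA(\psi')\leq(m+r)^{n+1}E^\beta(\varphi).
\]
We conclude by \eqref{eq:choice}.
\end{proof}

\subsection{The quantised entropy as an infimal convolution}

The divisor $D$ in the next proof is a version, on a normal test configuration, of the log-discrepancy models of \cite[\S9]{DZ26}. It need not be $\QQ$-Cartier, which is why Theorem \ref{thm:fujita} was proved for Weil divisors.

\begin{theorem}\label{thm:convolution}
For every $\varphi\in\cH$ and $\beta\in\QQ_{>0}$,
\[
 \Ent^\beta(\varphi)=\inf_{\mu\in\cM^1}\bigl(\Ent(\mu)+\beta J_\mu(\varphi)\bigr)
 =\inf_{\mu\in\MA(\cH)}\bigl(\Ent(\mu)+\beta J_\mu(\varphi)\bigr).
\]
\end{theorem}

\begin{proof}
Let $\mu\in\cM^1$, and let $\psi\in\cH$ satisfy $\beta(\psi-\varphi)\leq A_{X,B}$ on $X^\dv$. The left-hand side is continuous, so the inequality holds on $X^\an$. By the definition of $\|\mu\|$,
\[
 E^\NA(\psi)-E^\NA(\varphi)\leq J_\mu(\varphi)+\int(\psi-\varphi)\,d\mu\leq J_\mu(\varphi)+\beta^{-1}\Ent(\mu).
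\]
Thus $\Ent^\beta(\varphi)$ is at most the first infimum, which is at most the second.

We now bound the second infimum from above. All three quantities are unchanged when a rational constant is added to $\varphi$, so we assume that $\varphi\geq1$. Fix $\varepsilon>0$, and let $\Sigma$ be given by Proposition \ref{prop:finite}. Choose a test configuration $\cX$ which determines $\cL_\varphi$ and contains the divisors in $\Sigma$. Put
\[
 G:=\sum_{E\subset\cX_0}a_EE\geq0,\qquad D:=r\bigl(\cL_\varphi+\beta^{-1}G\bigr).
\]
Here $r$ is a positive integer such that $r\beta^{-1}G$ is integral, and both $rL$ and $r\cL_\varphi$ are base point free Cartier divisors. The Weil divisor $D$ is big, since it dominates the pullback of $r(L+X_0)$.

We apply Theorem \ref{thm:fujita} to $D$ on $\cX$. From now on, traces, exceptional divisors and Mather discrepancies are taken relative to $\cX$.

By \eqref{eq:gauss}, the space $H^0(\cX,mD)$ has the form \eqref{eq:graded}. Hence $P_m=r\cL_{\psi_m}$ for some $\psi_m\in\cH$ with $\psi_m\geq0$. Comparing orders along the components of $\cX_0$ gives $\psi_m\leq\varphi+\beta^{-1}A_{X,B}$ on $\Sigma$. By the choice of $\Sigma$,
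\begin{equation}\label{eq:energybound}
 E^\NA(\psi_m)\leq E^\beta(\varphi)+\varepsilon.
\end{equation}

Next we estimate the entropy of $\mu_m:=\MA(\psi_m)$. Consider the Cartier b-divisor
\[
 \Gamma:=\mathbf K_\cX+(\cX_{0,\mathrm{red}})^\sharp-\bigl(K_{X\times\PP^1}+B\times\PP^1+X_0\bigr).
\]
Every central divisor $E$ has $\ord_E(\cX_{0,\mathrm{red}})^\sharp\geq1$. So \eqref{eq:nash} and \eqref{eq:aE} give
\[
 a_E\leq\hat k_E+\ord_E\Gamma.
\]
The trace of $\Gamma$ is $G$ minus the strict transform of $B\times\PP^1$, and is therefore at most $G$. The Cartier b-divisor $\beta(r^{-1}D^\sharp-\cL_\varphi)$ is effective and has trace $G$. By Lemma \ref{lem:exceptional}, there is an effective exceptional Cartier b-divisor $Z$, independent of $m$, such that
\[
 \Gamma\leq\beta(r^{-1}D^\sharp-\cL_\varphi)+Z.
\]

Let $\cX_m\to\cX$ be a test configuration resolving $|mD|$. Since $\cL_{\psi_m}$ is nef and the three divisors on the right below are effective,
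\[
 V\Ent(\mu_m)=\sum_{E\subset\cX_{m,0}}a_E(\cL_{\psi_m}^n\cdot E)
 \leq\cL_{\psi_m}^n\cdot\Bigl(\widehat K_{\cX_m/\cX}+Z+\beta(r^{-1}D^\sharp-\cL_\varphi)\Bigr).
\]
By Theorem \ref{thm:fujita}(iii) and (ii), the contributions of $\widehat K_{\cX_m/\cX}$ and $Z$ are $O(m^{-1})$. Since $\langle D^n\rangle\cdot D=\vol(D)$, parts (i) and (ii) also give $P_m^n\cdot(D^\sharp-P_m)=O(m^{-1})$. We may therefore replace $r^{-1}D^\sharp$ by $\cL_{\psi_m}$, and obtain
\[
 \Ent(\mu_m)\leq\beta\int(\psi_m-\varphi)\,d\mu_m+O(m^{-1}).
\]

By Theorem \ref{thm:BJ}(i),
\[
 J_{\mu_m}(\varphi)=E^\NA(\psi_m)-E^\NA(\varphi)-\int(\psi_m-\varphi)\,d\mu_m.
\]
Combining the last two formulas with \eqref{eq:energybound} yields
\[
 \Ent(\mu_m)+\beta J_{\mu_m}(\varphi)\leq\Ent^\beta(\varphi)+\beta\varepsilon+O(m^{-1}).
\]
We let $m\to\infty$, and then $\varepsilon\to0$.
\end{proof}

\subsection{Entropy regularisation}

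\begin{theorem}\label{thm:regularisation}
For every $\mu\in\cM^1$ there are $\psi_j\in\cH$ such that $\MA(\psi_j)\to\mu$ strongly and $\Ent(\MA(\psi_j))\to\Ent(\mu)$. If $\mu=\MA(\varphi)$ with $\varphi\in\mathcal E^1$, we may also arrange that $\psi_j\to\varphi$ strongly.
\end{theorem}

\begin{proof}
Choose $\varphi_j\in\cH$ with $J_\mu(\varphi_j)\leq j^{-2}$. By Theorem \ref{thm:BJ}(ii), $\MA(\varphi_j)\to\mu$ strongly. If $\Ent(\mu)=+\infty$, lower semicontinuity shows that we can take $\psi_j=\varphi_j$.

Suppose that $\Ent(\mu)<+\infty$. Theorem \ref{thm:convolution}, applied to $\varphi_j$ with $\beta=j$, gives $\psi_j\in\cH$ such that $\mu_j:=\MA(\psi_j)$ satisfies
\[
 \Ent(\mu_j)+jJ_{\mu_j}(\varphi_j)\leq\Ent(\mu)+jJ_\mu(\varphi_j)+\frac1j\leq\Ent(\mu)+\frac2j.
\]
Both terms on the left are nonnegative. Hence $\limsup_j\Ent(\mu_j)\leq\Ent(\mu)$ and $J_{\mu_j}(\varphi_j)\to0$. By Theorem \ref{thm:BJ}(ii),
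\[
 d(\mu,\mu_j)\leq C\bigl(J_\mu(\varphi_j)+J_{\mu_j}(\varphi_j)\bigr)\longrightarrow0.
\]
Thus $\mu_j\to\mu$ strongly, and lower semicontinuity gives $\Ent(\mu_j)\to\Ent(\mu)$. The last assertion follows from Theorem \ref{thm:BJ}(iii), after adding suitable rational constants to the $\psi_j$.
\end{proof}

\section{Consequences for K-stability}\label{sec:stability}

\subsection{Equality of the stability thresholds}

\begin{theorem}\label{thm:thresholds}
Every polarised log canonical pair $(X,B;L)$ over $k$ satisfies
\[
 \sigma(\MA(\cH))=\sigma(\cM^\dv)=\sigma(\cM^1).
\]
In particular, K-semistability is equivalent to divisorial semistability, and uniform K-stability is equivalent to divisorial stability.
\end{theorem}

\begin{proof}
The inclusions $\MA(\cH)\subset\cM^\dv\subset\cM^1$ give $\sigma(\MA(\cH))\geq\sigma(\cM^\dv)\geq\sigma(\cM^1)$.

Conversely, suppose that $\mathrm M\geq\sigma\|\cdot\|$ on $\MA(\cH)$. Let $\mu\in\cM^1$, and let $\mu_j=\MA(\psi_j)$ be given by Theorem \ref{thm:regularisation}. Then $\|\mu_j\|\to\|\mu\|$, and Theorem \ref{thm:BJ}(iv) gives $\mathrm M(\mu_j)\to\mathrm M(\mu)$. Hence $\mathrm M(\mu)\geq\sigma\|\mu\|$.
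\end{proof}

\subsection{Variation of the polarisation}

The openness argument of \cite{BJ23} now applies to uniform K-stability in every characteristic.

\begin{corollary}\label{cor:open}
Let $(X,B)$ be a projective log canonical pair over $k$. The threshold $\sigma(\MA(\cH))$, viewed as a function of $L$, extends to a continuous real-valued function on the ample cone of $X$. In particular, if $(X,B;L)$ is uniformly K-stable, then so is $(X,B;L')$ for every ample $\QQ$-line bundle $L'$ whose numerical class is sufficiently close to that of $L$.
\end{corollary}

\begin{proof}
For an ample real class $\omega$, let $\sigma_\omega$ be the threshold $\sigma(\cM^1)$ computed with respect to $\omega$. By Theorem \ref{thm:thresholds}, it agrees with $\sigma(\MA(\cH))$ at rational classes. We have $\sigma_\omega>-\infty$ by Theorem \ref{thm:BJ}(iv), since $\Ent\geq0$. Testing on the Dirac mass at a nontrivial divisorial valuation shows that $\sigma_\omega<+\infty$.

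The entropy does not depend on $\omega$. So, as $\omega'\to\omega$, Theorem \ref{thm:BJ}(v) gives
\[
 \mathrm M_{\omega'}(\mu)=\mathrm M_\omega(\mu)+o(1)\|\mu\|_\omega,\qquad\|\mu\|_{\omega'}=(1+o(1))\|\mu\|_\omega,
\]
uniformly over all $\mu\in\cM^1$ of finite entropy. It follows that $\sigma_{\omega'}\to\sigma_\omega$.
\end{proof}

\end{document}
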